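# Bounded Independence Fools Polynomial Threshold Functions on the Hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove two main results on the amount of independence needed to $\epsilon$-fool a degree-$d$ polynomial threshold function $\mathrm{sign}(p(x))$ over $\{-1,1\}^n$.

Our first result is that if $p$ has integer coefficients of total magnitude $W$, then $O(d^4\log^5(dW/\epsilon)/\epsilon^2)$-wise independence suffices. It follows that polylogarithmic independence fools constant-depth circuits containing polylogarithmically many majority gates. This extends Braverman's theorem on $\mathsf{AC}^0$.

Our second result is that for arbitrary real coefficients, $(2^{O(d)}+d^{O(1)}\log^5(1/\epsilon))/\epsilon^2$-wise independence suffices. For every fixed $d$ this is optimal up to logarithmic factors. The earlier bounds were $\tilde O(\epsilon^{-9})$ for $d=2$ and $O_d(\epsilon^{-2^{O(d)}})$ in general.

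Both proofs rest on constructing low-degree approximate inverses of $p-\mathrm{i}t$ from random restrictions.

## 1 Introduction

A *degree-$d$ polynomial threshold function* (PTF) is a function $f=\mathrm{sign}(p)$ on $\{-1,1\}^n$, where $p$ is a real multilinear polynomial of degree at most $d$ and $\mathrm{sign}(0)=1$. A distribution $\mathcal D$ on $\{-1,1\}^n$ is *$k$-wise independent* if any $k$ or fewer coordinates are uniformly distributed. It *$\epsilon$-fools* a function $F$ if
$$\mathrm{err}_{\mathcal D}(F)\stackrel{\rm def}{=}\big|\mathbf E_{\mathcal D}[F]-\mathbf E[F]\big|\le\epsilon .$$
Unless a distribution is indicated, $x$ is uniform. We take $d\ge1$ and $0<\epsilon\le1/2$ throughout.

Diakonikolas, Gopalan, Jaiswal, Servedio and Viola [DGJ+09] proved that $\tilde O(1/\epsilon^2)$-wise independence fools every linear threshold function, and asked what happens in higher degree. Their theorem is the tool by which Diakonikolas and Servedio [DS09] carry anti-concentration bounds and low-weight approximators beyond the uniform distribution. For $d=2$, Diakonikolas, Kane and Nelson [DKN10] obtained $k=\tilde O(\epsilon^{-9})$. For general $d$, Kane [Kan11] obtained $k=O_d(\epsilon^{-2^{O(d)}})$ by an argument in Gaussian space, which passes to the cube through the invariance principle. We know of no better bounds on the cube. The known lower bound is $\Omega(d^2/\epsilon^2)$.

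Another obstacle in higher degree, noted in [DS09], was the lack of good bounds on total influence. The asymptotic Gotsman–Linial conjecture has now been proved [Ope26], and we use it. Small influence does not by itself imply that a function is fooled. For example, the indicator of a sparse linear code of large dual distance has tiny influence, yet the uniform distribution on the code is highly independent.

### 1.1 First main result: polynomial dependence on the degree.

A PTF has *weight $W$* if it is the sign of a polynomial with integer coefficients whose absolute values sum to at most $W$.

**Theorem 1** (First Main Theorem). *Every degree-$d$ PTF of weight $W\ge1$ is $\epsilon$-fooled by every $k$-wise independent distribution, for some $k=O(d^4\log^5(dW/\epsilon)/\epsilon^2)$.*

So polylogarithmic independence suffices for polylogarithmic degree and quasipolynomial weight. Bazzi [Baz09] and Braverman [Bra10] showed that polylogarithmic independence fools DNF formulas and $\mathsf{AC}^0$, respectively. Theorem 1 lets us add majority gates. Circuit size below counts wires.

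**Corollary 2.**

*(i) A size-$s$ circuit consisting of a majority gate on top of depth-$h$ AND/OR/NOT circuits is $\epsilon$-fooled by $(\log(s/\epsilon))^{O(h)}/\epsilon^2$-wise independence.*

*(ii) A constant-depth circuit of size $2^m$ with AND, OR and NOT gates, and at most $m$ majority gates in any positions, is $\epsilon$-fooled by $(m+\log(1/\epsilon))^{O(1)}/\epsilon^2$-wise independence. The exponent depends only on the depth.*

We know of no earlier polylogarithmic bound even for a majority of ANDs of logarithmic width.

**Techniques.** The sign function is an integral of the real parts of the functions $u\mapsto1/(u-\mathrm it)$. It therefore suffices to fool $1/q$, where $q=p-\mathrm it$. For any polynomial $b$,
$$\frac1q=(2b-qb^2)+\frac{(1-qb)^2}{q}. \tag{1}$$
The first term is a polynomial, and the second is bounded pointwise by the polynomial $|1-qb|^2/t$. So we only need a low-degree $b$ with $qb\approx1$ under the *uniform* distribution. The integral formula and identity (1), which underlies Newton's iteration for reciprocals, are classical.

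To find $b$, we show that a random restriction usually makes $p$ nearly constant in $L_2$, with bounds polynomial in $d$. We invert $q$ by a constant on each subcube and average over the set of free variables. The average is still an approximate inverse, and its Fourier coefficients decay exponentially.

Restriction lemmas of this kind were proved on the cube by Kabanets, Kane and Lu [KKL17], with at least exponential dependence on $d$. Versions with polynomial dependence in Gaussian space appear in [OST20, KM22].

### 1.2 Second main result: nearly optimal independence for arbitrary coefficients.

The weight needed to represent a PTF can be exponential in $n$. Our second result removes it from the bound.

**Theorem 3** (Second Main Theorem). *Every degree-$d$ PTF is $\epsilon$-fooled by every $k$-wise independent distribution, for some*
$$k=\frac{2^{O(d)}+d^{O(1)}\log^5(1/\epsilon)}{\epsilon^2}.$$

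Thus the correct exponent of $1/\epsilon$ is $2$ in every fixed degree.

**Techniques.** As in [DS09], anti-concentration is what allows large weights to be discarded. Our proof of Theorem 1 only needs $|p(x)|\ge\|p\|_2/R$ for most $x$, and its cost is polynomial in $\log R$. We show that a decision tree of depth $2^{O(d)}/\epsilon^2$ achieves this at its leaves, with $\log R=O(d^3+d^2\log(1/\epsilon))$. Related trees appear in [DSTW10, Kan12]. We can use a shallow tree because we can afford such a large $R$.

**Discussion.** Our theorems hold for every $k$-wise independent distribution. Generators designed specifically for PTFs or for circuits with a majority gate [LVW93, MZ13, Kan12] address a different question, and we make no claim about the best seed length. For arbitrary real coefficients, we do not obtain polynomial dependence on $d$; see Section 5.

**Organization.** Sections 2 and 3 prove Theorems 1 and 3. Section 4 gives the applications to circuits and to approximation.

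## 2 Theorem 1: Polynomial dependence on the degree

After some preliminaries, Section 2.2 proves the restriction lemma and Section 2.3 uses it to build approximate inverses. Section 2.4 deduces Theorem 1, and Section 2.5 discusses tightness.

### 2.1 Preliminaries.

#### 2.1.1 Fourier analysis and hypercontractivity.

We write $f=\sum_S\widehat f(S)\chi_S$, where $\chi_S(x)=\prod_{j\in S}x_j$, and $\|f\|=\|f\|_2$. Logarithms are natural and implied constants are absolute. A $k$-wise independent distribution gives every polynomial of degree at most $k$ its uniform expectation.

**Fact 4** (see [O'D14, Chapter 9]).

*(a) For $s\ge2$ and $f:\{-1,1\}^n\to\mathbb C$, we have $\|f\|_s^2\le\sum_S(s-1)^{|S|}|\widehat f(S)|^2$.*

*(b) If $f\ne0$ is real and has degree at most $d$, then $\|f\|\le e^d\|f\|_1$ and $\mathbf{Pr}[|f|>\|f\|/2]\ge9^{-d}/2$.*

The complex case of (a) follows from the real case and the triangle inequality in $L_{s/2}$. The last bound in (b) is the Paley–Zygmund inequality applied to $f^2$.

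#### 2.1.2 Influence and noise sensitivity.

The total influence of a Boolean function is $\mathrm{Inf}(f)=\sum_j\mathbf{Pr}[f(x)\ne f(x^{\oplus j})]$, where $x^{\oplus j}$ is $x$ with bit $j$ flipped.

**Theorem 5** [Ope26]. *Every degree-$d$ PTF on $m$ variables has total influence at most $8d\sqrt m$.*

For $B\subseteq[n]$, let $x^B$ be $x$ with the coordinates in $B$ resampled uniformly. An *$\eta$-random set* contains each element independently with probability $\eta$. The following consequences are standard (see [DRST14]).

**Lemma 6.** *Let $f$ be a degree-$d$ PTF.*

*(a) For disjoint sets $B_1,\dots,B_m$, we have $\sum_j\mathbf{Pr}[f(x)\ne f(x^{B_j})]\le8d\sqrt m$.*

*(b) For an $\eta$-random set $B$, we have $\mathbf{Pr}[f(x)\ne f(x^B)]\le12d\sqrt\eta$.*

*Proof.* Take independent uniform $x,x'$. For $y\in\{-1,1\}^m$, let $z(y)$ agree with $x'$ on each $B_j$ with $y_j=-1$, and with $x$ elsewhere. Each coordinate of $z(y)$ is affine in $y$, so $y\mapsto f(z(y))$ is a degree-$d$ PTF. Its expected total influence is the sum in (a).

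For (b), let $m=\lfloor1/\eta\rfloor$ and assign the coordinates independently to $m$ random blocks. Part (a) gives the bound $8d/\sqrt m\le12d\sqrt\eta$ for a $(1/m)$-random set. The probability in (b) equals $\frac12\big(1-\sum_S(1-\eta)^{|S|}\widehat f(S)^2\big)$, which is nondecreasing in $\eta$, and $\eta\le1/m$. □

### 2.2 Random restrictions make a polynomial nearly constant.

We first show that the value of a polynomial, and not only its sign, is stable under noise. Let
$$\psi(u,v)=\frac{(u-v)^2}{1+u^2+v^2}\le2.$$

**Lemma 7.** *Let $g$ be a real polynomial of degree at most $d$, let $B$ be $\eta$-random, and let $T\ge2$. Then*
$$\mathbf E\big[\psi(g(x),g(x^B))\big]=O\big(d\sqrt\eta\,\log T+\|g\|^2/T^2\big).$$

*Proof.* For $u,v\in[-T,T]$, every $s$ between $u$ and $v$ satisfies $s^2\le u^2+v^2$. Hence
$$\psi(u,v)\le\sqrt{2\psi(u,v)}\le\sqrt2\int_{-T}^T\frac{\mathbf 1[\mathrm{sign}(u-s)\ne\mathrm{sign}(v-s)]}{\sqrt{1+s^2}}\,ds .$$
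Apply Lemma 6(b) to $\mathrm{sign}(g-s)$ for each $s$. The event that $|g(x)|$ or $|g(x^B)|$ exceeds $T$ has probability at most $2\|g\|^2/T^2$. □

For the rest of Sections 2.2 and 2.3, fix a real polynomial $p$ of degree at most $d$ and $0<\delta\le1/2$. Put
$$L=\log\frac{2+\|p\|}{\delta}.$$
For $J\subseteq[n]$, let $p_{J,x}$ be the polynomial in the variables of $J$ obtained by fixing all other variables as in $x$. Denote its mean, variance and second moment by $\mu_J(x)$, $V_J(x)$ and $Q_J(x)=\mu_J(x)^2+V_J(x)$. None of these depends on $x_J$.

**Lemma 8.** *If $J$ is $\delta$-random, then*
$$\mathbf E_{J,x}\left[\frac{V_J(x)}{1+Q_J(x)}\right]=O\big(d^{3/2}\sqrt\delta\,L\big).$$

*Proof.* Let $\theta=1/(200d)$, let $B$ be a $\theta$-random subset of $J$, and let $A=J\setminus B$. Choose independent uniform signs $(\gamma_S)_{S\subseteq A}$, and define
$$g(x)=\sum_{S\subseteq A}\gamma_S\sum_{U\subseteq[n]\setminus A}\widehat p(S\cup U)\chi_U(x).$$
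We bound $\Psi=\mathbf E[\psi(g(x),g(x^B))]$ from above and from below.

*Upper bound.* The polynomial $g$ has degree at most $d$, and $\mathbf E_\gamma\|g\|^2=\|p\|^2$. Given $A$ and $\gamma$, the set $B$ is an $\eta$-random subset of $[n]\setminus A$, where $\eta=\delta\theta/(1-\delta+\delta\theta)\le2\delta\theta$. Lemma 7 with $T=e^L$ gives
$$\Psi=O\big(d\sqrt{\delta\theta}\,L+\delta^2\big)=O\big(\sqrt{d\delta}\,L\big).\tag{2}$$

*Lower bound.* Fix $J$, $B$ and the coordinates of $x$ outside $J$. Write $\varphi=p_{J,x}$, $V=V_J(x)$ and $Q=Q_J(x)$. Then
$$g(x)=\sum_{S\subseteq A}\sum_{U\subseteq B}\gamma_S\,\widehat\varphi(S\cup U)\chi_U(x).$$
Averaging over $\gamma$ and $x_B$ gives $\mathbf E[g(x)^2]=Q$, and the same holds for $g(x^B)$. Let
$$w_1=\sum_{|Y\cap B|=1}\widehat\varphi(Y)^2,\qquad w_2=\sum_{|Y\cap B|\ge2}\widehat\varphi(Y)^2 .$$
Write $D=g(x)-g(x^B)=D_1+D_2$, where $D_1$ collects the terms with $|U|=1$ and $D_2$ those with $|U|\ge2$. By orthogonality, $\mathbf E[D_1^2]=2w_1$ and $\mathbf E[D_2^2]=2w_2$.

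Now $D_1$ is a polynomial of degree $2$ in the independent signs $\gamma_S$, $x_j$ and $(x^B)_j$, where $j\in B$. By Fact 4(b),
$$\mathbf E|D|\ge e^{-2}\sqrt{2w_1}-\sqrt{2w_2},\qquad\text{and so}\qquad(\mathbf E|D|)^2\ge e^{-4}w_1-2w_2 .$$
By Cauchy–Schwarz, the conditional expectation of $\psi(g(x),g(x^B))$ is at least
$$\frac{(\mathbf E|D|)^2}{\mathbf E[1+g(x)^2+g(x^B)^2]}\ge\frac{e^{-4}w_1-2w_2}{1+2Q}.$$

We now average over $B\subseteq J$. For $1\le|Y|\le d$,
$$\mathbf{Pr}[|Y\cap B|=1]\ge|Y|\theta/2,\qquad\mathbf{Pr}[|Y\cap B|\ge2]\le|Y|\,d\theta^2/2 .$$
Since $e^{-4}/2-d\theta\ge1/250$, we get $\mathbf E_B[e^{-4}w_1-2w_2]\ge\theta V/250$. Therefore
$$\Psi\ge\frac{\theta}{500}\,\mathbf E_{J,x}\left[\frac{V_J(x)}{1+Q_J(x)}\right].$$
Comparing this with (2) proves the lemma. □

### 2.3 Low-degree approximate inverses.

**Lemma 9.** *There is an integer $r=O(dL/\delta)$ with the following property. For every $t\ge1$, some complex polynomial $b$ of degree at most $r$ satisfies*
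$$\|1-(p-\mathrm it)b\|^2=O\big(d^{3/2}\sqrt\delta\,L\big).$$

*Proof.* Let $q=p-\mathrm it$. With $J$ a $\delta$-random set, define
$$a_J(x)=\frac{\mu_J(x)+\mathrm it}{Q_J(x)+t^2},\qquad a=\mathbf E_J[a_J].$$
Then $|a_J|\le1/t$, and $a_J$ does not depend on $x_J$. Averaging over $x_J$ gives
$$\mathbf E_{x_J}|1-qa_J|^2=1-\frac{\mu_J^2+t^2}{Q_J+t^2}=\frac{V_J}{Q_J+t^2}\le\frac{V_J}{1+Q_J}.$$
By convexity and Lemma 8,
$$\|1-qa\|^2=O\big(d^{3/2}\sqrt\delta\,L\big).\tag{3}$$

We have $\widehat{a_J}(S)=0$ unless $S\cap J=\emptyset$. Cauchy–Schwarz thus gives $|\widehat a(S)|^2\le(1-\delta)^{|S|}\,\mathbf E_J|\widehat{a_J}(S)|^2$. By Parseval's identity,
$$\sum_S(1-\delta)^{-|S|}|\widehat a(S)|^2\le t^{-2}.\tag{4}$$

Let $b=\sum_{|S|\le r}\widehat a(S)\chi_S$. Put $s=2+8/\delta$ and $s'=2+\delta/2$, so that $1/s+1/s'=1/2$. Fact 4(a) and (4) give
$$\|a-b\|_{s'}^2\le\sum_{|S|>r}(1+\delta/2)^{|S|}|\widehat a(S)|^2\le e^{-\delta r/2}\,t^{-2}.$$
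Fact 4(a) also gives $\|q\|_s\le t+(9/\delta)^{d/2}\|p\|$. By Hölder's inequality,
$$\|q(a-b)\|\le\big(1+(9/\delta)^{d/2}\|p\|\big)e^{-\delta r/4}.$$
This is at most $\delta$ for a suitable $r=O(dL/\delta)$. Together with (3), this proves the lemma. □

**Lemma 10.** *For some $k=O(dL/\delta)$, every $k$-wise independent $\mathcal D$ and every $t\ge1$ satisfy*
$$\mathrm{err}_{\mathcal D}\left(\frac{t}{p-\mathrm it}\right)=O\big(d^{3/2}\sqrt\delta\,L\big).$$

*Proof.* Take $q$, $b$ and $r$ as above, and let $k=2(r+d)$. Since $|q|\ge t$, identity (1) gives, at every point of the cube,
$$\big|t/q-t(2b-qb^2)\big|\le|1-qb|^2.$$
Both $2b-qb^2$ and $|1-qb|^2$ are polynomials of degree at most $k$, so their expectations under $\mathcal D$ are the uniform ones. Hence $\mathrm{err}_{\mathcal D}(t/q)\le2\|1-qb\|^2$. □

### 2.4 Proof of Theorem 1.

We prove a more general statement, which is used again in Sections 3 and 4.

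**Theorem 11.** *For $R\ge2$ there is $k=O(d^4\log^5(dR/\epsilon)/\epsilon^2)$ such that the following holds. For every nonzero real polynomial $p$ of degree at most $d$ and every $k$-wise independent $\mathcal D$,*
$$\mathrm{err}_{\mathcal D}(\mathrm{sign}(p))\le\epsilon+4\,\mathbf{Pr}\big[|p(x)|\le\|p\|/R\big].$$

*Proof.* Rescale so that $\|p\|=R/\epsilon^2$. The probability in the statement is then $\alpha=\mathbf{Pr}[|p|\le\epsilon^{-2}]$. Set
$$\Lambda=\log(dR/\epsilon),\qquad\delta=\frac{\epsilon^2}{d^3\Lambda^4},\qquad T=R/\epsilon^3 .$$
Both $L$ and $\log T$ are $O(\Lambda)$. By Lemma 10, for some $k=O(d^4\Lambda^5/\epsilon^2)$ with $k\ge2d$, the distribution $\mathcal D$ fools each function
$$\frac t{p-\mathrm it}=\frac{tp}{p^2+t^2}+\mathrm i\,\frac{t^2}{p^2+t^2}\qquad(t\ge1)$$
with error $O(\epsilon/\Lambda)$. Define
$$G(u)=\frac2\pi\int_1^T\frac{u}{u^2+t^2}\,dt,\qquad H(u)=\frac{\epsilon^{-2}}{u^2+\epsilon^{-2}} .$$
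Integrating the real parts against $dt/t$ gives $\mathrm{err}_{\mathcal D}(G(p))=O(\epsilon)$. Taking the imaginary part at $t=1/\epsilon$ gives $\mathrm{err}_{\mathcal D}(H(p))=O(\epsilon)$.

For $u\ne0$,
$$|\mathrm{sign}(u)-G(u)|=\frac2\pi\Big(\arctan\frac1{|u|}+\arctan\frac{|u|}T\Big)\le\min\Big\{1,\frac1{|u|}\Big\}+\frac{|u|}T .$$
Considering $|u|\le1/\epsilon$ and $|u|>1/\epsilon$ separately, we obtain
$$|\mathrm{sign}(u)-G(u)|\le\epsilon+2H(u)+|u|/T.\tag{5}$$
This also holds at $u=0$.

Under the uniform distribution, $\mathbf E[H(p)]\le\alpha+\epsilon^2$. Under $\mathcal D$ this expectation is therefore at most $\alpha+O(\epsilon)$. Under both distributions $p$ has second moment $\|p\|^2$, so the expectation of $|p|/T$ is at most $\epsilon$.

Applying (5) under both distributions gives $\mathrm{err}_{\mathcal D}(\mathrm{sign}(p))\le4\alpha+O(\epsilon)$. To finish, replace $\epsilon$ by a small constant multiple of itself. □

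Now let $p$ have integer coefficients and weight $W$. The polynomial $2p+1$ has the same sign as $p$, is at least $1$ in absolute value everywhere, and has norm at most $2W+1$. Applying Theorem 11 to it with $R=2W+2$ proves Theorem 1. □

### 2.5 Discussion.

#### 2.5.1 A lower bound.

For completeness we recall the known lower bound, which uses the approximation of parity from [ABFR94].

**Proposition 12.** *For $\epsilon$ below an absolute constant, $\epsilon$-fooling all degree-$d$ PTFs, for all $n$, requires $k=\Omega(d^2/\epsilon^2)$.*

*Proof.* Let $n\ge d^2$, and let $\mathcal D$ be uniform on $\{x:\chi_{[n]}(x)=1\}$. This distribution is $(n-1)$-wise independent.

Let $w$ count the coordinates equal to $-1$, and put $a=\lfloor(n-d)/2\rfloor$. Let $f$ equal $(-1)^w$ for $a\le w\le a+d$, and be constant on each of the ranges $w\le a$ and $w\ge a+d$. As a function of $w$ it changes sign $d$ times, so it is a degree-$d$ PTF. Pascal's identity gives
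$$\mathbf E_{\mathcal D}[f]-\mathbf E[f]=\mathbf E[f\chi_{[n]}]=2^{1-n}\sum_{w=a}^{a+d-1}\binom{n-1}w=\Omega(d/\sqrt n).$$
Take $n$ to be a small constant multiple of $d^2/\epsilon^2$. □

#### 2.5.2 The role of the influence bound.

Theorem 5 enters our proofs only through Lemma 6. One may substitute Kane's earlier bound $\sqrt m\,(\log m)^{O(d\log d)}2^{O(d^2\log d)}$ [Kan14]. The same proofs then still give $k=\tilde O(1/\epsilon^2)$ in Theorem 3 for each fixed $d$. The polynomial dependence on $d$ in Theorem 1 needs [Ope26].

## 3 Theorem 3: Nearly optimal independence for arbitrary coefficients

The proof has three steps.

1. Show that a polynomial is anti-concentrated at a scale comparable to its top-degree part, once a few variables are excluded from that part.
2. Query those variables and recurse on the terms of lower degree.
3. Apply Theorem 11 at each leaf of the resulting decision tree.

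### 3.1 Anti-concentration from top-degree coefficients.

Our first lemma follows the approach to the polynomial Littlewood–Offord problem in [RV13, MNV16] (see also [Gre26]). We use blocks of variables in place of single monomials.

**Lemma 13.** *Let $u$ be a real polynomial of degree at most $j$, where $j\ge1$, and let $\sigma>0$. Suppose that $B_1,\dots,B_m$ are disjoint and that $\sum_{S\subseteq B_i,\,|S|=j}\widehat u(S)^2\ge\sigma^2$ for each $i$. Then*
$$\mathbf{Pr}[|u|\le\sigma/2]\le32j\,9^j/\sqrt m.$$

*Proof.* Fixing the variables outside $B_i$ does not change the degree-$j$ coefficients inside $B_i$, so the restricted polynomial has norm at least $\sigma$. By Fact 4(b), for every $x$ we have $|u(x^{B_i})|>\sigma/2$ with probability at least $9^{-j}/2$. Apply Lemma 6(a) to the degree-$2j$ PTF $\mathrm{sign}(\sigma^2/4-u^2)$. This gives
$$m\cdot\mathbf{Pr}[|u|\le\sigma/2]\cdot9^{-j}/2\le16j\sqrt m. \qquad □$$

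To find the blocks, we repeatedly pass to a spread link, a device used in [ALWZ21, KZ24].

**Lemma 14.** *Let $u$ be a real polynomial of degree at most $j$, where $j\ge1$, and let $m\ge1$. There is a set $H$ of at most $32jm$ variables such that the polynomial*
$$v=\sum_{|S|=j,\ S\cap H=\emptyset}\widehat u(S)\chi_S$$
*satisfies*
$$\mathbf{Pr}\left[|u|<\frac{\|v\|}{4(2^{11}jm^2)^{j/2}}\right]\le\frac{32j\,9^j}{\sqrt m}.$$

*Proof.* Put $M=32m$ and $\kappa=2jM$. Give each $j$-element set $S$ the mass $\widehat u(S)^2$.

Start with $H_0=\emptyset$. For $i=1,\dots,M$, let $\omega_i(C)$ be the total mass of the $j$-sets that contain $C$ and avoid $H_{i-1}$. If $\omega_i(\emptyset)=0$, take $H=H_{i-1}$; then $v=0$ and there is nothing to prove. Otherwise choose $C_i$ to maximize $\kappa^{|C|}\omega_i(C)$, and set $H_i=H_{i-1}\cup C_i$.

The sets $C_i$ are disjoint and have size at most $j$. Let $H=H_M$. We may assume $v\ne0$. Writing $W_i=\omega_i(C_i)$, maximality gives
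$$W_i\ge\kappa^{-j}\|v\|^2,\qquad\omega_i(C_i\cup U)\le\kappa^{-|U|}W_i\quad\text{whenever }U\cap C_i=\emptyset.\tag{6}$$

Assign each variable outside $H$ independently to a uniform index in $[M]$. Let $B_i$ consist of $C_i$ and the variables assigned to $i$. These blocks are disjoint. Let $X_i$ be the mass of the $j$-sets $S$ with $C_i\subseteq S\subseteq B_i$, and put $\ell=j-|C_i|$.

By (6), among the sets counted by $W_i$, those meeting $H\setminus C_i$ have mass at most $|H|W_i/\kappa\le W_i/2$. Hence
$$\mathbf E[X_i]\ge M^{-\ell}W_i/2.$$
For the second moment, group the pairs $(S,S')$ according to $U=(S\cap S')\setminus C_i$. Using (6) again,
$$\mathbf E[X_i^2]\le M^{-2\ell}W_i^2\sum_{c=0}^{\ell}\binom\ell c\Big(\frac M\kappa\Big)^c\le2M^{-2\ell}W_i^2 .$$
By the Paley–Zygmund inequality, with probability at least $1/32$ we have
$$X_i\ge M^{-\ell}W_i/4\ge\frac{\|v\|^2}{4(M\kappa)^j}.$$
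So some assignment gives at least $M/32=m$ blocks satisfying this bound. Since $M\kappa=2^{11}jm^2$, Lemma 13 completes the proof. □

### 3.2 A decision tree with anti-concentrated leaves.

Given a decision tree, let $\rho(x)$ be the restriction at the leaf reached by $x$. We write $u_\rho$ for $u$ restricted by $\rho$. Fix $0<\gamma<1/2$, and put
$$m=\big\lceil(32d\,9^d/\gamma)^2\big\rceil,\qquad K=\frac{4(2^{11}dm^2)^{d/2}}{\sqrt\gamma},\qquad Z=1+2K.$$

**Lemma 15.** *Let $0\le j\le d$. For every real polynomial $u$ of degree at most $j$, there is a decision tree of depth at most $32djm$ such that*
$$\mathbf{Pr}\big[\|u_{\rho(x)}\|>Z^j|u(x)|\big]\le3j\gamma.$$

*Proof.* We use induction on $j$; the case $j=0$ is trivial. For $j\ge1$, take $H$ and $v$ from Lemma 14, and query all the variables in $H$. For each outcome, the restricted polynomial is $v+u'$, where $u'$ has degree at most $j-1$. Continue with the tree for $u'$.

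Each of the following three inequalities fails with probability at most $\gamma$:
$$\frac{\|v\|}{\sqrt\gamma}\le K|u(x)|,\qquad|v(x)|\le\frac{\|v\|}{\sqrt\gamma},\qquad\|v_{\rho(x)}\|\le\frac{\|v\|}{\sqrt\gamma}.$$
For the first, this is Lemma 14. For the other two it is Markov's inequality, since $\mathbf E[v(x)^2]=\mathbf E\|v_{\rho(x)}\|^2=\|v\|^2$. By induction, $\|u'_{\rho(x)}\|\le Z^{j-1}|u'(x)|$ fails with probability at most $3(j-1)\gamma$.

When all four inequalities hold, we have $|u'(x)|\le(1+K)|u(x)|$, and so
$$\|u_{\rho(x)}\|\le\|v_{\rho(x)}\|+\|u'_{\rho(x)}\|\le\big(K+Z^{j-1}(1+K)\big)|u(x)|\le Z^j|u(x)|. \qquad □$$

### 3.3 Proof of Theorem 3.

Let $f=\mathrm{sign}(p)$. After adding a sufficiently small positive constant to $p$, we may assume that $p$ has no zeros on the cube.

Apply Lemma 15 with $j=d$ and $\gamma=\epsilon/(3d)$, and let $R=2Z^d$. The tree has depth at most $k_1=2^{O(d)}/\epsilon^2$. Moreover,
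$$\log R=O\big(d^3+d^2\log(1/\epsilon)\big),\qquad\mathbf{Pr}\big[|p(x)|\le\|p_{\rho(x)}\|/R\big]\le\epsilon.\tag{7}$$
Let $k_2$ be the independence required by Theorem 11 for this $R$. Then $k_2=d^{O(1)}\log^5(1/\epsilon)/\epsilon^2$.

Suppose $\mathcal D$ is $(k_1+k_2)$-wise independent. Each leaf has the same probability under $\mathcal D$ as under the uniform distribution. Conditioned on a leaf, the free variables are $k_2$-wise independent.

Apply Theorem 11 to $p_\rho$ at each leaf and average over the leaves. By (7), we get $\mathrm{err}_{\mathcal D}(f)\le5\epsilon$. Rescaling $\epsilon$ proves Theorem 3. □

## 4 Applications to circuits and to approximation

### 4.1 Majority gates.

We show that taking a majority of functions raises the required independence only polynomially. We use the following form of linear programming duality [Baz09]. If every $k_0$-wise independent distribution $\tau$-fools a real function $f$, then some polynomial $g\ge f$ of degree at most $k_0$ has $\mathbf E[g-f]\le\tau$.

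**Theorem 16.** *Let $k_0\ge1$. Suppose that each of $f_1,\dots,f_s:\{-1,1\}^n\to\{0,1\}$ is $(\epsilon/s)$-fooled by every $k_0$-wise independent distribution. For $\theta\in[s]$, let*
$$F=\mathrm{sign}(f_1+\dots+f_s-\theta+1/2).$$
*Then $F$ is $65\epsilon$-fooled by every $k$-wise independent distribution, for some*
$$k=O\big(k_0^4(k_0+\log(s/\epsilon))^5/\epsilon^2\big).$$

*Proof.* We may assume $\epsilon<1/8$. Choose polynomials $g_j\ge f_j$ by duality. Let
$$p=\sum_jg_j-\theta+1/2,\qquad X=\sum_j(g_j-f_j)\ge0.$$
Under any $k_0$-wise independent distribution, including the uniform one, $X$ has expectation at most $2\epsilon$. Hence $X<1/4$ except with probability $8\epsilon$. Whenever $X<1/4$, we have $\mathrm{sign}(p)=F$ and $|p|>1/4$.

Since $g_j\ge0$, we have $\|g_j\|_1=\mathbf E[g_j]\le2$. Fact 4(b) then gives $\|p\|\le3se^{k_0}$. Apply Theorem 11 with $d=k_0$ and $R=12se^{k_0}$. It gives $\mathrm{err}_{\mathcal D}(\mathrm{sign}(p))\le33\epsilon$. Replacing $\mathrm{sign}(p)$ by $F$ changes each of the two expectations by at most $16\epsilon$. □

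*Proof of Corollary 2.* By Braverman's theorem [Bra10], in the form proved by Tal [Tal17], AND/OR/NOT circuits of size $s$ and depth $h$ are $\tau$-fooled by $(\log(s/\tau))^{O(h)}$-wise independence. Theorem 16 now gives (i).

Beigel [Bei94] proved that a constant-depth circuit with $2^m$ AND/OR/NOT gates and $m$ majority gates is equivalent to a constant-depth circuit with $2^{m^{O(1)}}$ AND/OR/NOT gates and a single majority gate, located at the output. Thus (ii) follows from (i). □

### 4.2 Approximation under bounded independence.

The transfer results in Section 4 of [DS09] now extend to every degree, and the approximator need not depend on the distribution.

**Corollary 17.** *For some $k=(2^{O(d)}+d^{O(1)}\log^5(1/\epsilon))/\epsilon^2$, every $k$-wise independent $\mathcal D$ has the following properties.*

*(i) For every real polynomial $p$ of degree at most $d$ and every interval $I$,*
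$$\big|\mathbf{Pr}_{\mathcal D}[p\in I]-\mathbf{Pr}[p\in I]\big|\le\epsilon.$$

*(ii) For all degree-$d$ PTFs $f$ and $g$,*
$$\big|\mathbf{Pr}_{\mathcal D}[f\ne g]-\mathbf{Pr}[f\ne g]\big|\le\epsilon.$$

*Proof.* Both events are described by PTFs of degree $2d$, so Theorem 3 applies. For (i), since the cube is finite, we may assume $I=[a,b]$ and use $(p-a)(b-p)$. For (ii), represent $f$ and $g$ by polynomials with no zeros and take their product. □

For example, a linear threshold function $f$ has an $\epsilon$-approximating threshold function on $\mathrm{Inf}(f)^2\cdot\mathrm{poly}(1/\epsilon)$ variables [DS09]. It also has one with integer weights at most $\sqrt n\cdot(1/\epsilon)^{O(\log^2(1/\epsilon))}$ [DDFS14]. Each of these has error at most $2\epsilon$ under all $\tilde O(1/\epsilon^2)$-wise independent distributions simultaneously.

## 5 Conclusions and Future Work

Theorem 3 determines the dependence on $\epsilon$, up to logarithmic factors, in every fixed degree. Theorem 1 gives polynomial dependence on the degree whenever $\log W$ is polynomial in $d$. We expect a common strengthening.

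**Conjecture 1.** *Every degree-$d$ PTF on $\{-1,1\}^n$ is $\epsilon$-fooled by $\mathrm{poly}(d/\epsilon)$-wise independence.*

Approximate inverses of $p$ alone cannot prove this, because the dependence on $\|p\|$ in Lemma 9 cannot be removed. To see why, let $p$ be $M$ times a sum of $2^d$ disjoint $\{0,1\}$-valued ANDs of width $d$. Suppose $\|1-(p-\mathrm i)b\|^2\le1/8$ for polynomials $b$ of a fixed degree as $M\to\infty$. A limit of these polynomials is nonzero and vanishes whenever any of the ANDs holds, which forces its degree to be at least $2^d$. This particular threshold function is a DNF formula, so it is fooled for other reasons. A proof of the conjecture would have to uncover such structure in general.
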